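\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}

\title{Explosion of first-passage percolation on arbitrary trees and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when first-passage percolation on a locally finite graph explodes, that is, reaches infinitely many vertices in finite time. The graph and the rates of its edges are arbitrary. The edge weights are independent, and their laws share a shape that satisfies two regularity conditions at zero. Our main result states that explosion occurs if and only if the graph carries a random infinite path for which a certain entropy integral is finite. The same functional determines expected passage times up to a factor that does not depend on the graph. On an arbitrary tree, the criterion reduces to a series test, which also gives the lower quantiles of the explosion time up to a constant factor. This covers inhomogeneous age-dependent and pure-birth branching processes, with or without immediate offspring. The proofs replace the fixed-point equation of the smoothing transform by a resampling argument that originates in work on the sunflower lemma.
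\end{abstract}

\section{Introduction}

This paper is concerned with explosion in random growth processes, meaning that infinitely many individuals are born, or infinitely many sites are infected, before some finite time. The model is first-passage percolation. Every edge $e$ of a rooted graph carries an independent nonnegative weight $X_e$, and a vertex is reached at the time given by the smallest total weight of a path from the root to it. If the graph is a tree, this describes a branching population. On a general graph it describes the spread of an infection. The formal set-up is given in Section~\ref{subsec:model}.

The classical theory deals with branching processes in which all individuals reproduce according to the same law; see Grey \cite{Grey}, Bramson \cite{Bramson}, Vatutin \cite{Vatutin}, Amini et al.\ \cite{ADGO13} and Komj\'athy \cite{Komjathy}. Our starting point is the work of Alsmeyer, Kolesko, Meiners and Stonner \cite{AKMS} on Crump-Mode-Jagers (CMJ) processes with critical immediate offspring. They proved that a Poisson reproduction process with intensity $\delta_0+\mu_+$, where $t\mapsto\mu_+(0,t]$ is convex near zero, leads to explosion if and only if
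\begin{equation}\label{eq:AKMS}
\int_0^\eps\frac{\mu_+^{-1}(x)}{x|\log x|}\dd x\,<\,\infty\quad\text{for some }\eps\in(0,1).
\end{equation}
These results depend on homogeneity, which turns the law of the explosion time into a fixed point of a single smoothing transform.

Much less is known once homogeneity or the tree structure is given up. Pemantle and Peres \cite{PP94} solved the problem for spherically symmetric trees and weights whose distribution function behaves like a power at zero. For example, if each vertex of generation $n-1$ has $f(n)$ children, $f$ is nondecreasing and the weights are standard exponential, then explosion is equivalent to $\sum_n1/f(n)<\infty$. More general weights on such trees were treated in \cite{ADGO17}. There are also criteria for particular graphs, among them $\Z^2$ at criticality \cite{DLW}, the configuration model \cite{BDH} and scale-free spatial graphs \cite{KL}, and conditions for pure-birth CMJ processes \cite{GI}. For a general graph with exponential weights, the effective resistance is a lower bound for the expected passage time \cite{LPP}. This bound can be far from sharp, as the binary tree is transient but not explosive. We are not aware of an earlier necessary and sufficient condition for general trees, even with standard exponential weights.

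We give such a condition for every locally finite graph (Theorem~\ref{thm:explosion}). It resembles the characterization of transience by flows of finite energy \cite{TLyons} and the capacity criterion for percolation on trees \cite{RLyons}: explosion occurs if and only if some random infinite path is sufficiently unpredictable. The relevant notion of unpredictability involves the entropy of all finite pieces of the path. The criterion comes from a two-sided estimate for the expected minimal weight in an arbitrary family of sets (Theorem~\ref{thm:mean}). For trees and for symmetric layered graphs, we convert it into series tests (Theorems~\ref{thm:tree} and~\ref{thm:layered}), of which \eqref{eq:AKMS} is an instance. We further determine the lower quantiles of the explosion time up to a constant factor (Theorem~\ref{thm:quantile}). The behavior of its law near zero was raised as a problem in \cite{Komjathy}. Finally, we show that explosion passes from a wide class of dependent weights to independent ones (Theorem~\ref{thm:comparison}).

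Our upper bound uses an idea from combinatorics. Alweiss, Lovett, Wu and Zhang \cite{ALWZ} showed that a well spread random set can be exchanged for another one that lies mostly inside an independent Bernoulli sample. Frankston, Kahn, Narayanan and Park \cite{FKNP} developed this to prove a conjecture of Talagrand \cite{Talagrand}, and deduced a one-sided bound on minimal weights that is the closest predecessor of Theorem~\ref{thm:mean}. Proofs by coding and entropy are due to Rao \cite{Rao} and Tao \cite{Tao}. We use the formulation by planting and resampling from the posterior law, as in Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}. Our contribution is a functional for which this argument, run over all time scales, is matched by a lower bound on every graph.

\section{Assumptions and main results}

\subsection{First-passage percolation}\label{subsec:model}

Let $G$ be a locally finite graph with root $\varnothing$. Multiple edges and oriented edges are allowed. A \emph{ray} is an infinite self-avoiding path that starts at $\varnothing$, and we assume that there is at least one. Each edge $e$ has a \emph{rate} $c_e\in(0,\infty]$. The weights $X_e$ are independent and satisfy
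\begin{equation}\label{eq:weights}
\Prob(X_e>t)\,=\,\e^{-\mu_e(t)},\qquad \mu_e(t)\,:=\,c_e\,\mu(t),\quad t>0,
\end{equation}
where $\mu:[0,\infty)\to[0,\infty)$ is nondecreasing and right-continuous, with $\mu(0)=0$ and $\mu(t)>0$ for $t>0$. Thus $X_e$ is the first point of a Poisson process with cumulative intensity $\mu_e$. Edges with $c_e=\infty$ have weight zero. We identify a path with the set of its edges of finite rate, and the edge sets $A,B,S$ below contain only such edges. We write
\[
X(A):=\sum_{e\in A}X_e,\qquad c_A:=\prod_{e\in A}c_e,\qquad \mu_A(t):=\prod_{e\in A}\mu_e(t).
\]
The \emph{explosion time} is $T:=\inf_\gamma X(\gamma)$, where $\gamma$ ranges over all rays. Let $M_k$ be the minimal weight of a self-avoiding path with $k$ edges that starts at the root. By K\H{o}nig's lemma,
\begin{equation}\label{eq:Konig}
M_k\uparrow T\quad\text{as }k\to\infty,
\end{equation}
and the infimum defining $T$ is attained. A minimizing ray is called a \emph{geodesic}; taking the lexicographically first one gives a measurable choice. It follows from \eqref{eq:Konig} that $T$ is the infimum of the times by which infinitely many vertices have been reached.

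\begin{definition}
The model is called \emph{explosive} if $\Prob(T<\infty)>0$.
\end{definition}

\subsection{Preliminaries}

Fix $L>1$ and put
\[
\alpha(t)\,:=\,\log\frac{\mu(t)}{\mu(t/L)},\quad t>0.
\]
Unless stated otherwise, we assume that
\begin{gather}
\alpha(t)\,\geq\,\log2\quad\text{for all }t>0,\tag{A1}\label{A1}\\
\alpha(s)\,\leq\,\kappa\,\alpha(t)\quad\text{for all }0<t\leq s\text{ and some }\kappa\geq1.\tag{A2}\label{A2}
\end{gather}
Condition \eqref{A1} is a form of the scaling condition used for the comparison results in \cite{AKMS}, and it holds with $L=2$ for every convex $\mu$. It implies that all weights are finite. The letter $K$ denotes finite constants that depend only on $L$ and $\kappa$ and may change from line to line. We write $x\asymp y$ if $x/K\leq y\leq Kx$, where both sides may be infinite.

The generalized inverse $\mu^{-1}(y):=\inf\{t\geq0:\mu(t)\geq y\}$ satisfies
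\begin{equation}\label{eq:inverse}
\mu(\mu^{-1}(y))\geq y,\qquad t<\mu^{-1}(y)\iff\mu(t)<y,\qquad \mu^{-1}(2y)\leq L\mu^{-1}(y).
\end{equation}

\begin{remark}\label{rem:scope}
(i) Explosion depends only on the weights $X_e\wedge r$, for any $r>0$, and hence only on $\mu$ near zero. If \eqref{A1} and \eqref{A2} hold for arguments in $(0,r]$, redefine $\mu(t)$ as $2\mu(r)(t/r)^\beta$ for $t\geq r$, where $L^\beta=2$. Then $\alpha$ is bounded and at least $\log 2$ on $[r,\infty)$, so both conditions hold everywhere, with a new $\kappa$. The explosion criteria therefore apply if $\mu$ is regularly varying at zero with positive index, which includes exponential, uniform, gamma and Weibull weights. They also apply if $\mu(t)=\exp(-t^{-\beta})$ or $\mu(t)=\exp(-\exp(t^{-\beta}))$ near zero.

(ii) Random graphs and random rates are covered by conditioning. In this way one obtains age-dependent and Bellman-Harris processes whose offspring numbers have any joint law, independent of the lifetimes, and CMJ processes with Poisson reproduction. Pure-birth CMJ processes are obtained by joining each individual to its first child and to its next sibling. Immediate offspring, and atoms of the weights at zero in general, are covered by conditioning on the set of zero weights and giving those edges the rate $\infty$. Reproduction point processes with arbitrarily dependent birth times are not covered.
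\end{remark}

Write $H(S):=-\sum_A\Prob(S=A)\log\Prob(S=A)$ for the entropy of a random set $S$.

\begin{definition}\label{def:piece}
Let $\gamma$ be a random set of edges. A \emph{piece} of $\gamma$ is a random finite set $S\subseteq\gamma$ with finitely many possible values. It need not be connected, and it may depend on additional randomness. A piece is \emph{$t$-compressible} if
\begin{equation}\label{eq:compressible}
H(S)\,\leq\,\E\Big[\sum_{e\in S}\log\frac1{\mu_e(t)}\Big].
\end{equation}
We set $n_\gamma(t):=\sup\{\E|S|:S\text{ is a $t$-compressible piece of }\gamma\}$.
\end{definition}

The function $n_\gamma$ is nonnegative and nonincreasing, and it depends only on the law of $\gamma$. If $\gamma'\subseteq\gamma$, then $n_{\gamma'}\leq n_\gamma$. For standard exponential weights, \eqref{eq:compressible} reads $H(S)\leq\E|S|\log(1/t)$. Informally, a compressible piece has too few possible positions for one of them to consist of edges with weights well below $t$.

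For a finite measure $\theta$ on the set of rays, let $\theta(A)$ denote the mass of the rays that contain $A$. For a ray $\gamma$, define
\begin{equation}\label{eq:Sigma}
\Sigma_\theta(\gamma)\,:=\,\sum_{m\geq1}\ \sup_{A\subseteq\gamma,\ m\leq|A|<\infty}\mu^{-1}\Big(\big(\theta(A)/c_A\big)^{1/|A|}\Big),
\end{equation}
with $\sup\emptyset:=0$.

\subsection{Explosion results}

Our main result is the following characterization.

\begin{theorem}\label{thm:explosion}
For every locally finite rooted graph and all rates, the following are equivalent:
\begin{enumerate}
\item[(i)] The model is explosive.
\item[(ii)] $\E[T]<\infty$.
\item[(iii)] There exists a random ray $\gamma$ such that $\displaystyle\int_0^1n_\gamma(t)\dd t<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) For $\mu(t)=t$, one particular kind of piece already gives the energy that appears in the resistance bound of \cite{LPP}. Let $q_e:=\Prob(e\in\gamma)$, and let $B$ be a finite set of edges with $q_e\geq\e\,c_et$. Then $H(\gamma\cap B)\leq\sum_{e\in B}q_e\log(\e/q_e)$, so $\gamma\cap B$ is $t$-compressible. Hence $\int_0^\infty n_\gamma(t)\dd t\geq\e^{-1}\sum_eq_e^2/c_e$.

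(ii) The proof that (iii) implies (i) does not use \eqref{A2}, but \eqref{A1} cannot be omitted. Join $n-1$ to $n$ by $w_n$ parallel edges of rate one, where $w_n\to\infty$ and $\sum_n\e^{-w_n}=\infty$, and let $\mu(1)=1$. By the Borel-Cantelli lemma there is no explosion. For a piece $S$ of the uniform ray that meets the bundles with indices in $I$, we have $H(S)\geq\E[\sum_{n\in I}\log w_n]$. This gives $n_\gamma(t)\leq\sum_n\log^+(\e/(w_n\mu(t)))$, which is integrable on $(0,1)$ if $\mu$ tends to zero slowly enough.
\end{remark}

On a tree, the entropy can be removed from the criterion.

\begin{theorem}\label{thm:tree}
If there is a probability measure $\theta$ on the rays such that $\Sigma_\theta(\gamma)<\infty$ on a set of positive $\theta$-measure, then the model is explosive. If $G$ is a tree, this condition is also necessary.
\end{theorem}

If $G$ is a tree and all rates equal one, the suprema in \eqref{eq:Sigma} may be restricted to initial segments. With $\gamma_n$ denoting the $n$-th edge of $\gamma$, the condition becomes
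\begin{equation}\label{eq:tree-test}
\sum_{m\geq1}\ \sup_{n\geq m}\ \mu^{-1}\big(\theta(\gamma_n)^{1/n}\big)\,<\,\infty.
\end{equation}
The integral \eqref{eq:AKMS} is what this test yields for trees of doubly exponential growth.

\begin{corollary}\label{cor:doubly}
Let $G$ be a tree with all rates equal to one, and let $1<a\leq b$. Suppose there is a probability measure $\theta$ on the rays such that, for all large $n$, generation $n$ has at most $\exp(b^n)$ edges, each of $\theta$-mass at most $\exp(-a^n)$. Then the model is explosive if and only if \eqref{eq:AKMS} holds with $\mu$ in place of $\mu_+$.
\end{corollary}

For Galton-Watson trees with heavy power-law tails, such as those obtained by collapsing critical immediate offspring, this test is known from \cite{ADGO13,Komjathy,AKMS}.

In the presence of symmetry, no measure has to be found. Call $G$ a \emph{symmetric layered graph} if the following conditions hold. Its vertices are arranged in generations, the root being alone in generation $0$. Each edge is oriented from some generation $n-1$ to generation $n$ and has a finite rate $c_n$ that depends only on $n$. Finally, there is a probability measure $\theta$ on the rays under which, for every finite $I\subseteq\N$, the trace $\{\gamma_n:n\in I\}$ is uniform on the set $G_I$ of all possible traces. The last condition holds whenever the root-preserving automorphisms act transitively on the rays, as one sees from the Haar measure of this compact group. Put
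\[
\Sigma(\eps)\,:=\,\sum_{m\geq1}\ \sup_{m\leq|I|<\infty}\mu^{-1}\bigg(\Big(\frac{\eps}{|G_I|\prod_{n\in I}c_n}\Big)^{1/|I|}\bigg).
\]

\begin{theorem}\label{thm:layered}
A symmetric layered graph is explosive if and only if $\Sigma(1)<\infty$.
\end{theorem}

This includes all spherically symmetric trees. For an example with cycles, let generation $n$ have $w_n$ vertices and join consecutive generations completely. Then $|G_I|=\prod_{n\in I\cup(I-1)}w_n$. Take standard exponential weights, $a,b\geq0$, and $w_n=\lceil n^a\rceil$ or $\lceil n^b\rceil$ according to the parity of $n\geq1$. Then explosion occurs if and only if $a+b>2$, whereas the effective resistance is finite as soon as $a+b>1$.

The next result requires neither \eqref{A2} nor a common shape of the weights.

\begin{theorem}\label{thm:comparison}
Let the $X_e$ be independent with $\Prob(X_e>t)=\e^{-\mu_e(t)}$, where each $\mu_e$ has the properties of $\mu$ listed after \eqref{eq:weights} and satisfies \eqref{A1} with the same $L$. Let $(Y_e)$ be a family of $[0,\infty]$-valued random variables, not necessarily independent, such that for some $a<\infty$
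\begin{equation}\label{eq:subindependent}
\Prob(Y_e\leq y_e\text{ for all }e\in A)\,\leq\,\prod_{e\in A}a\,\mu_e(y_e)
\end{equation}
for all finite $A$ and all $y_e>0$. If, with positive probability, some ray has finite $Y$-weight, then the model with the weights $X_e$ is explosive.
\end{theorem}

\subsection{Passage time results}

Theorem~\ref{thm:explosion} rests on the following estimate. It applies in particular to point-to-point passage times in finite graphs and to the times $M_k$.

\begin{theorem}\label{thm:mean}
Let $\cH$ be a nonempty family of subsets of a finite set of edges, or the family of all rays of $G$. Then
\begin{equation}\label{eq:mean}
\E\Big[\min_{A\in\cH}X(A)\Big]\ \asymp\ \inf_\gamma\int_0^\infty n_\gamma(t)\dd t,
\end{equation}
where the infimum extends over all random elements $\gamma$ of $\cH$.
\end{theorem}

\begin{remark}
For exponential weights with arbitrary rates, the constants in \eqref{eq:mean} are universal. Suppose that all rates are one, that $|\gamma|\leq\ell$, and that $\Prob(A\subseteq\gamma)\leq p^{|A|}$ for all $A$. Then $n_\gamma\leq\ell\,\1_{(0,p]}$, so the expected minimum is at most $K\ell p$. This special case of the upper estimate is the bound proved in \cite{FKNP} for uniform weights.
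\end{remark}

Let $Q(\eps):=\inf\{t\geq0:\Prob(T\leq t)\geq\eps\}$ denote the quantile function of the explosion time. Let $G^{(N)}$ be the graph obtained by identifying the roots of $N$ disjoint copies of $G$.

\begin{theorem}\label{thm:quantile}
Let $0<\eps\leq1/2$ and $N:=\lfloor1/(2\eps)\rfloor$. The following assertions hold.
\begin{enumerate}
\item[(a)] $Q(\eps)\asymp\inf_\gamma\int_0^\infty n_\gamma(t)\dd t$, where $\gamma$ ranges over the random rays of $G^{(N)}$.
\item[(b)] If $G$ is a tree, then $Q(\eps)\asymp\inf_\theta\int\Sigma_{\eps\theta}\dd\theta$, where $\theta$ ranges over the probability measures on the rays of $G$.
\item[(c)] If $G$ is a symmetric layered graph, then $Q(\eps)\asymp\Sigma(\eps)$.
\end{enumerate}
\end{theorem}

For instance, let each vertex of generation $n-1$ of a tree have $\lceil n^a\rceil$ children, where $a>1$, and take standard exponential weights. Then (c) shows that $-\log\Prob(T\leq t)$ is of order $t^{-1/(a-1)}$ as $t\downarrow0$.

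\subsection{Outline}

Theorem~\ref{thm:mean} is proved in Section~\ref{sec:mean}. In Section~\ref{subsec:graphs} we deduce the results for arbitrary graphs, and Section~\ref{subsec:trees} treats trees and layered graphs. Section~\ref{sec:comparison} contains the comparison with dependent weights. An elementary consequence of \eqref{A1} and \eqref{A2} is proved in the appendix.

\section{Proof of Theorem \ref{thm:mean}}\label{sec:mean}

\subsection{The upper bound}

In this subsection, $\cE$ is a finite set of edges of finite rate. We first describe a single resampling step. It is an entropy version of the arguments in \cite{ALWZ,FKNP,Tao,MNSZ} in which nothing is assumed about the random set.

\begin{lemma}\label{lem:resampling}
Let $R$ be a random subset of $\cE$. Let $W$ be independent of $R$ and contain each $e\in\cE$ independently with probability $p_e=1-\e^{-u_e}$, where $0<u_e<\infty$. Put $Z:=R\cup W$. Given $(R,W)$, draw $R'$ from the conditional law of $R$ given $Z$. Then $S:=R'\setminus W$ is a subset of $R$, and
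\begin{equation}\label{eq:resampling}
H(S)\,\leq\,\E\Big[\sum_{e\in S}\log\frac1{u_e}\Big]+\E|R|\log4.
\end{equation}
\end{lemma}

\begin{proof}
Since $R'\subseteq Z$, we have $S\subseteq R$. Write $q(B):=\Prob(R=B)$, $p_B:=\prod_{e\in B}p_e$ and $u_B:=\prod_{e\in B}u_e$. For $B\subseteq z\subseteq\cE$ we have $\Prob(W\cup B=z)=\Prob(W=z)/p_B$. Hence
\[
\Lambda(z)\,:=\,\sum_{B\subseteq z}\frac{q(B)}{p_B}
\]
is the density of the law of $Z$ with respect to the law of $W$. As relative entropy is nonnegative, $\E[\log\Lambda(Z)]\geq0$. Moreover,
\[
\Prob(R'=B'\mid R,W)\,=\,\frac{q(B')\,\1\{B'\subseteq Z\}}{p_{B'}\,\Lambda(Z)}.
\]
For $A\subseteq B\cap B'$, it follows that
\begin{align*}
\E\big[\Lambda(Z)\1\{R=B,\,R'=B',\,S=A\}\big]
&=q(B)q(B')\,\frac{\Prob(B'\setminus W=A)}{p_{B'}}\\
&=q(B)q(B')\prod_{e\in A}\frac{1-p_e}{p_e}\ \leq\ \frac{q(B)q(B')}{u_A}.
\end{align*}
Define a probability distribution on the subsets of $\cE$ by $\pi(A):=\sum_{B\supseteq A}2^{-|B|}q(B)$, and note that $\pi(S)>0$ almost surely. Summation over $A$, $B$ and $B'$ gives
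\[
\E\bigg[\Lambda(Z)\,\frac{u_S\,2^{-|R|-|R'|}}{\pi(S)}\bigg]\ \leq\ \sum_{A:\,\pi(A)>0}\frac{\pi(A)^2}{\pi(A)}\ =\ 1.
\]
The sets $R$ and $R'$ have the same law. Thus Jensen's inequality yields
\[
\E[\log\Lambda(Z)]+\E[\log u_S]-\E|R|\log4-\E[\log\pi(S)]\,\leq\,0.
\]
The first term is nonnegative, and $-\E[\log\pi(S)]\geq H(S)$ by Gibbs' inequality. This proves \eqref{eq:resampling}.
\end{proof}

We now iterate this step, starting with the smallest weights.

\begin{proposition}\label{prop:upper}
Assume only \eqref{A1}. Let $\gamma$ be a random element of a family $\cH$ of subsets of $\cE$, and let $0<r<\infty$. Then, with $K$ depending only on $L$,
\[
\E\Big[\min_{A\in\cH}\sum_{e\in A}(X_e\wedge r)\Big]\,\leq\,K\int_0^rn_\gamma(t)\dd t.
\]
\end{proposition}

\begin{proof}
Choose $m\in\N$ so large that $\ell:=L^m$ and $k:=\lfloor(2^m-1)/16\rfloor$ satisfy $\ell\geq2$ and $2^{-k}\ell\leq1/2$. Put $t_j:=r\ell^{-j}$ for $j\geq0$, and fix $J\in\N$.

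Realize the $X_e$ as the first points of independent Poisson processes with cumulative intensities $\mu_e$. Give every point an independent uniform color from $\{1,\ldots,k\}$. We consider $kJ$ rounds, one for each pair consisting of a scale $j\in\{1,\ldots,J\}$ and a color. The $k$ rounds of scale $J$ come first, then those of scale $J-1$, and so on. If round $i$ has scale $j$, let $W_i$ be the set of edges that have a point of the corresponding color in $(t_j,t_{j-1}]$. The sets $W_i$ are independent. Each of them is of the form required in Lemma~\ref{lem:resampling}, with
\begin{equation}\label{eq:u}
u_e\,=\,\frac{\mu_e(t_{j-1})-\mu_e(t_j)}{k}\,\geq\,\frac{2^m-1}{k}\,\mu_e(t_j)\,\geq\,16\,\mu_e(t_j)
\end{equation}
by \eqref{A1}. Put $O_i:=W_1\cup\dots\cup W_i$ and $O_0:=\emptyset$.

Let $\gamma^0$ be a copy of $\gamma$ that is independent of the colored Poisson processes. We construct $\gamma^1,\ldots,\gamma^{kJ}\in\cH$ recursively and write $R_i:=\gamma^i\setminus O_i$. In round $i$, using fresh randomness, draw $\gamma^i$ from the conditional law of $\gamma^{i-1}$ given
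\[
W_1,\ \ldots,\ W_{i-1}\quad\text{and}\quad R_{i-1}\cup W_i.
\]
Then $(\gamma^i,W_1,\ldots,W_{i-1})$ has the same law as $(\gamma^{i-1},W_1,\ldots,W_{i-1})$. Consequently, the last set $\gamma^*:=\gamma^{kJ}$ satisfies
\begin{equation}\label{eq:invariance}
\E|\gamma^*\setminus O_i|\,=\,\E|R_i|,\quad 0\leq i\leq kJ.
\end{equation}

Consider a round $i$ of scale $j$, and condition on the values of $W_1,\ldots,W_{i-1}$. Let $\E'$ and $H'$ denote expectation and entropy under this conditional law. Lemma~\ref{lem:resampling} applies with $R=R_{i-1}$, $W=W_i$ and $R'=\gamma^i\setminus O_{i-1}$, so that $S=R_i$. In particular $R_i\subseteq R_{i-1}$, and by induction $R_i\subseteq\gamma^0$. The conditioning does not affect the law of $\gamma^0$. Hence, under the conditional law, $R_i$ is a piece of a copy of $\gamma$. By \eqref{eq:resampling} and \eqref{eq:u},
\[
H'(R_i)\,\leq\,\E'\Big[\sum_{e\in R_i}\log\frac1{\mu_e(t_j)}\Big]+\big(\E'|R_{i-1}|-2\,\E'|R_i|\big)\log4.
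\]
So either $\E'|R_i|\leq\frac12\E'|R_{i-1}|$, or $R_i$ is $t_j$-compressible and $\E'|R_i|\leq n_\gamma(t_j)$. Averaging over the condition, we obtain
\[
\E|R_i|\,\leq\,\tfrac12\,\E|R_{i-1}|+n_\gamma(t_j).
\]
Let $a_j:=\E|R_{k(J-j)}|$ for $0\leq j\leq J$. The $k$ rounds of scale $j$ give $a_{j-1}\leq2^{-k}a_j+2n_\gamma(t_j)$, and therefore
\[
t_{j-1}a_{j-1}\,\leq\,\tfrac12\,t_ja_j+2\ell\,t_jn_\gamma(t_j).
\]
Since $n_\gamma$ is nonincreasing and $\ell\geq2$, we have $t_jn_\gamma(t_j)\leq2\int_{t_{j+1}}^{t_j}n_\gamma(t)\dd t$. Summation over $j$ and $a_J\leq|\cE|$ yield
\begin{equation}\label{eq:sum-a}
\sum_{j=0}^Jt_ja_j\,\leq\,2t_J|\cE|+8\ell\int_0^rn_\gamma(t)\dd t.
\end{equation}

Finally, $X_e\wedge r\leq t_J+\sum_{j=1}^Jt_{j-1}\1\{X_e>t_j\}$. The set $O_{k(J-j)}$ consists of the edges with a point in $(t_J,t_j]$, so it contains no edge with $X_e>t_j$. By \eqref{eq:invariance},
\[
\E\Big[\sum_{e\in\gamma^*}(X_e\wedge r)\Big]\,\leq\,t_J|\cE|+\ell\sum_{j=1}^Jt_ja_j.
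\]
We insert \eqref{eq:sum-a} and let $J\to\infty$. This gives the assertion with $K=8\ell^2$.
\end{proof}

\subsection{The lower bound}

For $x\geq0$ and $t>0$, put $D(x,t):=\log_L^+(L^4x/t)$. Note that
\begin{equation}\label{eq:D}
\int_0^\infty D(x,t)\dd t\,=\,\frac{L^4x}{\log L}\qquad\text{and}\qquad D(x,t)\,\leq\,\frac{Kx}{t}.
\end{equation}
The next lemma is a first moment estimate.

\begin{lemma}\label{lem:first-moment}
Let $t>0$, and let $\pi$ be a nonnegative summable function on the finite sets of edges. There is a random variable $V\geq0$, depending only on the weights, such that $\E[V]\leq\sum_A\pi(A)$ and, for all $A$ with $\pi(A)>0$,
\begin{equation}\label{eq:first-moment}
\log\frac{2^{|A|}\pi(A)}{\mu_A(t/L)}\ \leq\ \log V+6\kappa\,\alpha(t)\sum_{e\in A}D(X_e,t).
\end{equation}
\end{lemma}

\begin{proof}
Let $v_e:=\mu_e(t/L)/2$ and $\phi_e(u):=v_e^{-1}\min\{1,(v_e/(2u))^2\}$. This function is nonincreasing and has integral one over $(0,\infty)$. The weight $X_e$ has the law of $\mu^{-1}(\tau/c_e)$, where $\tau$ is standard exponential. By \eqref{eq:inverse}, we conclude that $\E[\phi_e(\mu_e(X_e))]\leq\E[\phi_e(\tau)]\leq1$. By independence,
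\[
V\,:=\,\sum_A\pi(A)\prod_{e\in A}\phi_e(\mu_e(X_e))
\]
has expectation at most $\sum_A\pi(A)$. Furthermore,
\[
\log\phi_e(\mu_e(X_e))\,=\,\log\frac2{\mu_e(t/L)}-2\log^+\frac{4\mu(X_e)}{\mu(t/L)}.
\]
Now bound $V$ from below by the term indexed by $A$ and apply Lemma~\ref{lem:auxiliary}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
For a finite edge set, the upper bound on the expected minimum follows from Proposition~\ref{prop:upper} as $r\to\infty$. For rays, we apply this to the first $k$ edges of a random ray $\gamma$. We obtain $\E[M_k]\leq K\int_0^\infty n_\gamma(t)\dd t$, and conclude by \eqref{eq:Konig}.

For the converse, we may assume that the expected minimum is finite. Let $\gamma$ be a minimizer, and let $S$ be a $t$-compressible piece of $\gamma$. We may realize $S$ on an extension of the probability space of the weights. Let $\pi$ be the law of $S$. By \eqref{eq:compressible},
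\[
\E\Big[\log\frac{\pi(S)}{\mu_S(t/L)}\Big]\,=\,-H(S)+\E\Big[\log\frac1{\mu_S(t)}\Big]+\alpha(t)\,\E|S|\,\geq\,\alpha(t)\,\E|S|.
\]
We take expectations in \eqref{eq:first-moment} with $A=S$. Since $\E[\log V]\leq\log\E[V]\leq0$, this gives
\[
n_\gamma(t)\,\leq\,6\kappa\,\E\Big[\sum_{e\in\gamma}D(X_e,t)\Big].
\]
By \eqref{eq:D}, integration over $t$ yields $\int_0^\infty n_\gamma(t)\dd t\leq K\,\E[X(\gamma)]$.
\end{proof}

\section{Explosion criteria}

\subsection{Arbitrary graphs -- Proof of Theorem \ref{thm:explosion}}\label{subsec:graphs}

Let $T^{(N)}$ denote the explosion time of $G^{(N)}$. A ray of $G^{(N)}$ stays in one copy of $G$, so $T^{(N)}$ is the minimum of $N$ independent copies of $T$.

\begin{lemma}\label{lem:quantile}
Let $0<\eps\leq1/2$ and $N=\lfloor1/(2\eps)\rfloor$. Then $Q(\eps)\asymp\E[T^{(N)}]$. Moreover, $\E[T]<\infty$ if the model is explosive.
\end{lemma}

\begin{proof}
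Let $(X_e')$ and $(X_e'')$ be independent copies of the family of weights. By \eqref{A1}, we have $\Prob(X_e>Lt)\leq\Prob(X_e'\wedge X_e''>t)$. We can therefore couple the weights so that $X_e\leq L(X_e'\wedge X_e'')$ for all $e$. Then $T\leq L(T'\wedge T'')$, with the obvious notation. Hence $\Prob(T>Lt)\leq\Prob(T>t)^2$, and the same holds for $T^{(N)}$. By iteration, for all $q\in(0,\infty)$ and $N\in\N$,
\begin{equation}\label{eq:tail}
\E[T^{(N)}]\,\leq\,q+\sum_{k\geq0}L^{k+1}q\,\Prob(T>q)^{2^kN}.
\end{equation}
The case $N=1$ gives the second assertion.

For $N=\lfloor1/(2\eps)\rfloor$ we have
\begin{equation}\label{eq:N}
2\eps\,\leq\,1/N\,\leq\,4\eps.
\end{equation}
If $q>Q(\eps)$, then $\Prob(T>q)^N\leq(1-\eps)^N\leq\e^{-1/4}$, so \eqref{eq:tail} yields $\E[T^{(N)}]\leq KQ(\eps)$. Conversely, suppose that $s:=2\,\E[T^{(N)}]$ is finite. By Markov's inequality, $1/2\leq\Prob(T^{(N)}\leq s)\leq N\,\Prob(T\leq s)$. Thus $\Prob(T\leq s)\geq\eps$, that is, $Q(\eps)\leq s$.
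\end{proof}

Theorem~\ref{thm:quantile}(a) follows from this lemma and Theorem~\ref{thm:mean}.

\begin{proof}[Proof of Theorem \ref{thm:explosion}]
Lemma~\ref{lem:quantile} shows that (i) implies (ii), and Theorem~\ref{thm:mean} shows that (ii) implies (iii). Assume (iii), and apply Proposition~\ref{prop:upper} with $r=1$ to the first $k$ edges of $\gamma$. The resulting bound does not depend on $k$. By \eqref{eq:Konig} for the weights $X_e\wedge1$, there is almost surely a ray along which these weights are summable. Only finitely many of its edges satisfy $X_e>1$, and all weights are finite. Hence $T<\infty$ almost surely.
\end{proof}

\subsection{Trees and layered graphs -- Proofs of Theorems \ref{thm:tree}, \ref{thm:layered} and \ref{thm:quantile}}\label{subsec:trees}

We record two consequences of \eqref{eq:inverse}. First,
\begin{equation}\label{eq:scaling}
\theta'\leq2^k\theta\quad\text{implies}\quad\Sigma_{\theta'}\leq L^k\,\Sigma_\theta,\qquad k\in\N.
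\end{equation}
Second, the $m$-th term in \eqref{eq:Sigma} exceeds $t$ if and only if $\theta(A)>\mu_A(t)$ for some finite $A\subseteq\gamma$ with $|A|\geq m$. Therefore
\begin{equation}\label{eq:nu}
\Sigma_\theta(\gamma)=\int_0^\infty\nu_\theta(\gamma,t)\dd t,\qquad\nu_\theta(\gamma,t):=\sup\big\{|A|:A\subseteq\gamma\text{ finite},\ \theta(A)>\mu_A(t)\big\}.
\end{equation}

\begin{proposition}\label{prop:series-upper}
On every graph, $\E[T]\leq K\int\Sigma_\theta\dd\theta$ for each probability measure $\theta$ on the rays.
\end{proposition}

\begin{proof}
We may assume that the integral is finite. Let $\gamma$ have law $\theta$, and let $x_m$ denote the $m$-th term of the series $\Sigma_\theta(\gamma)$. By \eqref{eq:inverse}, every nonempty finite $A\subseteq\gamma$ satisfies $\theta(A)\leq\mu_A(x_{|A|})$.

Let $S$ be a $t$-compressible piece of $\gamma$. Since $\Prob(S=A)\leq\theta(A)$, we have $H(S)\geq-\E[\log\theta(S)]$. Together with \eqref{eq:compressible}, this gives $\E[\log(\theta(S)/\mu_S(t))]\geq0$. As $x_m$ is nonincreasing in $m$, it follows that
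\[
\alpha(t)\,\E|S|\ \leq\ \E\Big[\log\frac{\theta(S)}{\mu_S(t/L)}\Big]\ \leq\ \E\Big[\sum_{m=1}^{|S|}\log^+\frac{\mu(x_m)}{\mu(t/L)}\Big].
\]
Lemma~\ref{lem:auxiliary} now yields $n_\gamma(t)\leq3\kappa\,\E[\sum_mD(x_m,t)]$. We integrate over $t$ using \eqref{eq:D} and apply Theorem~\ref{thm:mean}.
\end{proof}

On a tree, this bound is attained up to a constant by the law of a geodesic.

\begin{proposition}\label{prop:series-lower}
Let $G$ be a tree. Let $\gamma$ be a geodesic, possibly selected with additional randomness, and let $\theta$ be its law. Then $\int\Sigma_\theta\dd\theta\leq K\,\E[T]$.
\end{proposition}

\begin{proof}
We may assume $\E[T]<\infty$. Fix $t>0$, and call an edge $e$ \emph{slow} if $\mu_e(t/L)<1$. For a slow edge $e$, let $B_e$ be the set of slow edges on the path from the root up to and including $e$. Call $e$ \emph{active} if it is slow and $\theta(B_e)>\mu_{B_e}(t/L)$. Let $F$ be the event that $\gamma$ contains an active edge. Define $\pi(B_e):=2^{-|B_e|}\theta(B_e)$ for active $e$, and let $\pi$ vanish on all other sets. For each $k\geq1$, a ray contains at most one slow edge $e$ with $|B_e|=k$. Hence
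\[
\sum_A\pi(A)\,=\,\E\Big[\sum_{e\in\gamma\text{ active}}2^{-|B_e|}\Big]\,\leq\,\Prob(F).
\]
Let $V$ be the random variable from Lemma~\ref{lem:first-moment}, so that $\E[V]\leq\Prob(F)$. For every active $e\in\gamma$,
\begin{equation}\label{eq:active}
0\ <\ \log\frac{\theta(B_e)}{\mu_{B_e}(t/L)}\ \leq\ \log V+6\kappa\,\alpha(t)\sum_{f\in\gamma}D(X_f,t).
\end{equation}

Now let $A\subseteq\gamma$ be finite and nonempty with $\theta(A)>\mu_A(t)$. Let $B$ be the set of slow edges of $\gamma$ up to and including the last edge of $A$. Since $G$ is a tree, every ray that contains $A$ also contains $B$, so $\theta(B)\geq\theta(A)$. By the definition of slow edges, $\mu_B(t/L)\leq\mu_A(t/L)$. Thus
\[
\log\frac{\theta(B)}{\mu_B(t/L)}\ \geq\ \log\frac{\theta(A)}{\mu_A(t/L)}\ >\ \alpha(t)\,|A|\ >\ 0.
\]
In particular, $B$ is nonempty and equals $B_e$ for an active edge $e\in\gamma$. It follows that $\nu_\theta(\gamma,t)=0$ outside $F$ and, by \eqref{eq:active},
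\[
\alpha(t)\,\nu_\theta(\gamma,t)\ \leq\ \1_F\log V+6\kappa\,\alpha(t)\sum_{f\in\gamma}D(X_f,t).
\]
The last sum is integrable by \eqref{eq:D}, and $\E[\1_F\log V]\leq\E[\1_F(V-1)]\leq0$. We take expectations, divide by $\alpha(t)$ and integrate over $t$. The assertion follows from \eqref{eq:nu} and \eqref{eq:D}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Choose $s<\infty$ and $k\in\N$ such that the set $\{\Sigma_\theta\leq s\}$ has $\theta$-measure at least $2^{-k}$. Let $\theta'$ be $\theta$ conditioned on this set. By \eqref{eq:scaling}, $\Sigma_{\theta'}\leq L^ks$ holds $\theta'$-almost surely, so $\E[T]<\infty$ by Proposition~\ref{prop:series-upper}. Conversely, if $G$ is an explosive tree, then $\E[T]<\infty$ by Lemma~\ref{lem:quantile}. By Proposition~\ref{prop:series-lower}, the law of a geodesic has the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:doubly}]
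For every $d>1$, the substitution $x=\exp(-d^y)$ shows that the integral condition is equivalent to $\sum_n\mu^{-1}(\exp(-d^n))<\infty$. If it holds, then so does \eqref{eq:tree-test}, because $\theta(\gamma_n)^{1/n}\leq\exp(-a^{n/2})$ for large $n$. Conversely, for large $n$, the first $n$ edges of any random ray $\gamma$ form a piece of entropy at most $b^n$. Thus $n_\gamma(t)\geq n$ for $t<\mu^{-1}(\exp(-b^n))$. If the integral diverges, Theorem~\ref{thm:explosion} therefore rules out explosion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quantile}(b) and (c)]
For a probability measure $\theta$ on the rays of $G$, let $\theta^{(N)}$ be the law of the ray of $G^{(N)}$ that picks a uniform copy of $G$ and then has law $\theta$. For a nonempty set $A$ within one copy, $\theta^{(N)}(A)=\theta(A)/N$. By \eqref{eq:N} and \eqref{eq:scaling},
\begin{equation}\label{eq:copies}
\int\Sigma_{\eps\theta}\dd\theta\ \leq\ \int\Sigma_{\theta^{(N)}}\dd\theta^{(N)}\ \leq\ L^2\int\Sigma_{\eps\theta}\dd\theta.
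\end{equation}
Lemma~\ref{lem:quantile} and Proposition~\ref{prop:series-upper} now give $Q(\eps)\leq K\int\Sigma_{\eps\theta}\dd\theta$ on every graph. This is the upper bound in (b). It is also the upper bound in (c), since $\Sigma_{\eps\theta}(\gamma)=\Sigma(\eps)$ for every ray $\gamma$ when $\theta$ is the measure in the definition of a symmetric layered graph.

Let $G$ be a tree. In each of the $N$ copies take the lexicographically first geodesic, and choose uniformly among those of minimal weight. The result is a geodesic of the tree $G^{(N)}$. By symmetry, its law is $\theta^{(N)}$ for some $\theta$. The lower bound in (b) follows from \eqref{eq:copies}, Proposition~\ref{prop:series-lower} and Lemma~\ref{lem:quantile}.

Let $G$ be a symmetric layered graph, and let $\gamma$ be any random ray of $G^{(N)}$. Its trace on a finite set $I\subseteq\N$ takes at most $N|G_I|\leq|G_I|/\eps$ values. This trace is therefore $t$-compressible whenever $\eps/|G_I|>\prod_{n\in I}c_n\mu(t)$. Hence $n_\gamma(t)\geq m$ whenever the $m$-th term of $\Sigma(\eps)$ exceeds $t$, and so $\int_0^\infty n_\gamma(t)\dd t\geq\Sigma(\eps)$. The lower bound in (c) now follows from part (a).
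\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:layered}]
By Lemma~\ref{lem:quantile}, explosion is equivalent to $Q(1/2)<\infty$. By Theorem~\ref{thm:quantile}(c) and \eqref{eq:inverse}, we have $Q(1/2)\asymp\Sigma(1/2)\asymp\Sigma(1)$.
\end{proof}

\section{Comparison with dependent weights}\label{sec:comparison}

To prove Theorem~\ref{thm:comparison}, we label each edge of a $Y$-geodesic with the order of magnitude of its weight, and then apply Theorem~\ref{thm:mean} to the labeled edges.

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Let $\gamma$ be a ray of minimal $Y$-weight. For some $s<\infty$, the event $\{\sum_{e\in\gamma}Y_e\leq s\}$ has probability $\delta>0$. After conditioning on it, \eqref{eq:subindependent} holds with $a/\delta$ in place of $a$. By \eqref{A1}, multiplying all $Y_e$ by $L$ halves this constant. Enlarging $s$, we may thus assume that $a=1$ and that $\sum_{e\in\gamma}Y_e\leq s$ almost surely.

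Fix $k\in\N$. For each of the first $k$ edges $e$ of $\gamma$, let $j(e)$ be the least integer $j$ with $L^j\geq Y_e\vee(1/k)$. Let $\hat\gamma$ be the set of the $k$ pairs $(e,j(e))$. It takes values in a finite family $\cH$ of sets $A$ that satisfy
\begin{equation}\label{eq:labels}
\sum_{(e,j)\in A}L^j\,\leq\,L(s+1).
\end{equation}
By \eqref{eq:subindependent}, $\Prob(B\subseteq\hat\gamma)\leq\prod_{(e,j)\in B}\mu_e(L^j)$ for every finite set $B$ of pairs. So every piece $S$ of $\hat\gamma$ satisfies
\begin{equation}\label{eq:spread}
H(S)\,\geq\,\E\Big[\sum_{(e,j)\in S}\log\frac1{\mu_e(L^j)}\Big].
\end{equation}

Define $\beta>0$ by $L^\beta=\sqrt2$. Give the pairs $(e,j)$, $j\in\Z$, independent weights $U_{e,j}$ with
\[
\Prob(U_{e,j}>t)\,=\,\exp\big(-\mu_e(L^j)\,(t/L^j)^\beta\big).
\]
These weights are of the form \eqref{eq:weights} with the shape $t^\beta$, which satisfies \eqref{A1} and \eqref{A2} with $L^2$ in place of $L$ and $\kappa=1$. If $S$ is $t$-compressible for these weights, then \eqref{eq:spread} implies $\E[\sum_{(e,j)\in S}\log(L^j/t)]\geq0$. Adding $\E|S|$ to both sides, we find
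\[
n_{\hat\gamma}(t)\,\leq\,\E\Big[\sum_{(e,j)\in\hat\gamma}\log^+\frac{\e\,L^j}{t}\Big],\qquad\text{so that}\qquad\int_0^\infty n_{\hat\gamma}(t)\dd t\,\leq\,\e\,L(s+1).
\]
Put $\tilde X_e:=\inf_{j\in\Z}(U_{e,j}\vee L^j)$. Theorem~\ref{thm:mean} and \eqref{eq:labels} show that the expected minimal $\tilde X$-weight of a self-avoiding path of $k$ edges from the root is at most $K(s+1)$, with $K$ depending only on $L$.

It remains to compare $\tilde X_e$ with $X_e$. By \eqref{A1}, for $t>0$,
\[
-\log\Prob(\tilde X_e>t)\,=\sum_{j:\,L^j\leq t}\mu_e(L^j)\Big(\frac t{L^j}\Big)^\beta\leq\,\mu_e(t)\sum_{i\geq0}2^{-i}\,2^{(i+1)/2}\,\leq\,8\mu_e(t)\,\leq\,\mu_e(L^3t).
\]
Thus $X_e$ is stochastically dominated by $L^3\tilde X_e$, and the $\tilde X_e$ are independent. We conclude that $\E[M_k]\leq K(s+1)$ for all $k$, whence $\E[T]<\infty$ by \eqref{eq:Konig}.
\end{proof}

\appendix
\section{An auxiliary lemma}

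The following estimate is the only place where \eqref{A2} is used.

\begin{lemma}\label{lem:auxiliary}
For all $x\geq0$ and $t>0$,
\[
\log^+\frac{4\mu(x)}{\mu(t/L)}\ \leq\ 3\kappa\,\alpha(t)\,D(x,t).
\]
\end{lemma}

\begin{proof}
If $x\leq t/L^3$, then $4\mu(x)\leq\mu(t/L)$ by \eqref{A1}, and the left-hand side vanishes. Otherwise $D(x,t)>1$. Let $k\geq0$ be the least integer with $xL^{-k}\leq t$. By \eqref{A2} and the monotonicity of $\mu$,
\[
\log\frac{\mu(x)}{\mu(t/L)}\,=\,\sum_{i=0}^{k-1}\alpha(xL^{-i})+\log\frac{\mu(xL^{-k})}{\mu(t/L)}\,\leq\,(k\kappa+1)\,\alpha(t).
\]
Since $\log4\leq2\alpha(t)$, the quantity to be estimated is at most $(k+3)\kappa\,\alpha(t)$. If $k=0$, the claim follows from $D(x,t)>1$. If $k\geq1$, then $x>L^{k-1}t$, and hence $D(x,t)>k+3$.
\end{proof}

\end{document}
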